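\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gl}{\mathrm{Gl}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Supercritical sharpness and locality of interlacement percolation on graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

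\begin{abstract}
We study the vacant set of random interlacements on an arbitrary transient transitive graph of polynomial growth. We prove that at every level below the critical value $u_*$, the large vacant clusters in a ball are connected to each other, outside an event of stretched exponentially small probability. No sprinkling appears in this statement. At all non-critical levels the radius of a finite cluster has a stretched exponential tail. We also prove that $u_*$ is local: it converges along every sequence of transient transitive graphs with a local limit of polynomial growth. The proofs use no lattice symmetry, and on $\mathbb{Z}^d$ they give a short new proof of the sharpness of the phase transition.
\end{abstract}

\section{Introduction}

Random interlacements were introduced by Sznitman \cite{Sz} on $\mathbb{Z}^d$, $d\ge3$, to describe the local picture left by a random walk on a large torus or cylinder. Teixeira \cite{Te} constructed them on every transient weighted graph, proved the Harris-FKG inequality for their vacant set, and began the study of how its percolation depends on the geometry of the graph.

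On $\mathbb{Z}^d$ the non-critical phases are now well understood. The transition is non-degenerate \cite{Sz,SS}. Its sharpness was proved by Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira in \cite{DGRST} and two companion articles, and local uniqueness without sprinkling was obtained by Goswami, Rodriguez and Shulzhenko \cite{GRS}. These works rely on the Euclidean geometry. On other graphs of polynomial growth, such as the Cayley graphs of the Heisenberg group, local uniqueness was to our knowledge available only at small levels, see Drewitz, Pr\'evost and Rodriguez \cite{DPR}. In this article we treat the whole supercritical phase on all such graphs.

Let $\G=(V,\mathcal E)$ be a connected, locally finite, vertex-transitive graph of degree $\Delta$, with weight $1/\Delta$ on each edge and a fixed vertex $o$. We assume that $\G$ is transient and that the volume of the ball $B_r=B(o,r)$ is bounded by a polynomial in $r$. The law $\PP_u$ of the vacant set $\V^u=V\setminus\I^u$ at level $u$ is characterized by
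\begin{equation}\label{eq:law}
\PP_u[K\subset\V]=\exp(-u\,\mathrm{cap}(K)),\quad\text{for finite }K\subset V.
\end{equation}
We write $\lr$ for connection by a vacant path, and set
\begin{equation}
\theta_n(u)=\PP_u[o\lr\partial B_n],\qquad\theta(u)=\lim_n\theta_n(u),\qquad u_*=\inf\{u\ge0;\ \theta(u)=0\}.
\end{equation}

Our main result is Theorem~\ref{th:main}. It states that
\begin{equation}\label{eq:main}
\parbox{0.84\textwidth}{for every $0<u<u_*$, with probability at least $1-Ce^{-N^c}$, the set $\V^u$ connects $B_{N/10}$ to $\partial B_N$, and all $x\in B_N$ with $x\lr\partial B(x,N/10)$ belong to one cluster of $\V^u\cap B_{2N}$.}
\end{equation}
The proof also covers the subcritical side, and we obtain in Corollary~\ref{cor:tail} that
\begin{equation}\label{eq:tail}
\PP_u[o\lr\partial B_N,\ o\nlr\infty]\le Ce^{-N^c},\quad\text{for every positive }u\ne u_*.
\end{equation}

We then let the graph vary. Say that $\G_j\to\G$ if, for every $r$, the rooted balls of radius $r$ in $\G_j$ and $\G$ are eventually isomorphic. Theorem~\ref{th:local} states that
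\begin{equation}\label{eq:local}
u_*(\G_j)\to u_*(\G),\quad\text{whenever the $\G_j$ are transient, transitive and $\G_j\to\G$.}
\end{equation}
For Bernoulli percolation, the counterparts of \eqref{eq:main} and \eqref{eq:local} are due to Contreras, Martineau and Tassion \cite{CMT,CMT2}; see \cite{DERST,EH} for supercritical sharpness and locality without growth assumptions. We do not treat superpolynomial growth, and we do not decide whether $\theta(u_*)=0$.

\vspace{4mm}

Let us describe the proofs and the origin of their ingredients.

The general plan comes from \cite{DGRS,DGRST}. One approximates the interlacements by Poisson clouds of finite walks. If disconnecting a ball is never very unlikely, one can change the length of the walks at a small cost in the level. This contradicts the sharpness of the finite range model. The main difficulty in these works is to turn a pivotal ball into a pivotal variable, which is done by surgeries in the lattice. We replace them by a covariance inequality, Lemma~\ref{lem:cov}. It needs only positive association and serves both to open and to close a ball. It is a relative of an argument of Cerf \cite{Ce}.

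To apply it we need a lower bound on connection probabilities in all directions. In the absence of symmetry, we obtain it from a subpolynomial one-arm bound, by alternating two-arm and two-point estimates in the spirit of \cite{Ce,CMT}. For the finite range model we adapt the exploration of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}.

Once disconnection is very unlikely at one scale, we merge clusters by sprinkling, as Benjamini and Tassion \cite{BT} do, and we identify the resulting giant cluster by its density, as in \cite{DRS}. To reach thin clusters without sprinkling, we reroute trajectories along the occupied set itself. Related reroutings were used to prove uniqueness of the infinite cluster in \cite{Te2,MS}.

\vspace{4mm}

Section~\ref{sec:model} contains the approximation by finite walks and a renormalization lemma. The covariance inequality and the a priori bounds are in Section~\ref{sec:cov}. In Section~\ref{sec:disc} we find scales at which disconnection is unlikely. Section~\ref{sec:super} proves \eqref{eq:main} and \eqref{eq:tail}, and Section~\ref{sec:local} proves \eqref{eq:local}.

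In each argument the levels stay in a compact subinterval of $(0,\infty)$. Positive constants $c,C$ may depend on this interval, on the graph and on parameters that have been fixed, and they may change between occurrences. Numbered constants keep their value.

\section{The model and its approximation by finite walks}\label{sec:model}

We write $d$ for the graph distance, $B(K,r)$ for the set of vertices within distance $r$ of $K$, and $\partial B(x,r)$ for the set of vertices at distance $\lfloor r\rfloor$ from $x$. A $\kappa$-path is a sequence of vertices with consecutive distances at most $\kappa$. Simple random walk has law $P_x$, transition probabilities $p_n$ and Green function $g$.

The following facts are classical, see \cite{Wo,HS}. There is an integer $D\ge3$ such that
\begin{equation}\label{eq:growth}
|B_r|\asymp r^D\quad\text{and}\quad g(x,y)\asymp(1+d(x,y))^{2-D}.
\end{equation}
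Moreover, for $\lambda,r,n\ge1$ and finite $K$,
\begin{equation}\label{eq:geom}
|B_{\lambda r}|\le C\lambda^D|B_r|,\qquad|B(K,1)\setminus K|\ge c|K|^{2/3},\qquad p_n(x,y)\le Cn^{-3/2}.
\end{equation}
The last bound implies $\mathrm{cap}(K)\ge c|K|^{1/3}$. If $K$ is finite and connected, $V\setminus K$ has exactly one infinite component. Let $\widehat K$ be its complement and $\Pi(K)=B(K,1)\setminus\widehat K$. By \cite{BB,Ti}, see also \cite{CMT}, there is $\kappa=\kappa(\G)$ such that
\begin{equation}\label{eq:cut}
\text{any two vertices of $\Pi(K)$ are joined by a $\kappa$-path in $\Pi(K)$.}
\end{equation}

The set $\I^u$ is the trace of the trajectories with label at most $u$ in a Poisson process of intensity $\nu\otimes du$, see \cite{Te}. The measure $\nu$ is invariant under time reversal, and for $F\ge0$,
\begin{equation}\label{eq:palm}
\int\sum_n1\{w_n=x\}F(w_{n+\cdot})\,\nu(dw)=E_x[F].
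\end{equation}
We use one result on the occupied set, from Section 4 of \cite{DPR}, whose hypotheses hold by \eqref{eq:growth}. For fixed $u>0$, with probability at least $1-Ce^{-r^c}$,
\begin{equation}\label{eq:DPR}
\text{any two vertices of $\I^u\cap B_r$ are joined by a path in $\I^u\cap B_{Cr}$.}
\end{equation}

Let $\mathsf P=\sum_xP_x$, viewed as a measure on paths $w=(w_0,\dots,w_{T-1})$, and let $\nu_T=\mathsf P/T$. We denote by $\PP^T_u$ the law of the set $\V$ of vertices not visited by a Poisson process of intensity $u\nu_T$. Decomposing at the last visit to $K$, we see that the paths meeting $K$ have $\nu_T$-measure
\[
\frac1T\sum_{j<T}\sum_{x\in K}P_x[X_1,\dots,X_j\notin K]\ \xrightarrow[T\to\infty]{}\ \mathrm{cap}(K).
\]
Hence $\PP_u^T\to\PP_u$ on local events. The word \emph{increasing} always refers to the vacant set. The Harris-FKG and Poincar\'e inequalities and the Mecke and Russo formulas for Poisson processes can be found in \cite{LP}.

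We now compare two lengths. Couplings of this kind are central in \cite{DGRST}; the one below needs only \eqref{eq:geom}. For large $T$, put
\[
t=\lfloor T^{9/10}\rfloor,\qquad T_+=2T+t,\qquad T_-=2T-2t,\qquad\eps=T^{-1/100}.
\]
Partition $V$ into the Voronoi cells $Q$ of a maximal $T$-separated set, and let $Q^*=B(Q,3T)$. Each cell lies within distance $T$ of its center, and each vertex belongs to at most $C$ of the sets $Q^*$. For $T'\in\{T_+,T_-\}$, let $\alpha_Q$ be the restriction of $\nu_{T'}$ to the paths starting in $Q$.

\begin{lemma}\label{lem:double}
There are measures $\beta_Q$ on the paths with $T$ vertices contained in $Q^*$ such that
\begin{equation}\label{eq:sumbeta}
(1-C\eps)\nu_T\le\sum_Q\beta_Q\le(1+C\eps)\nu_T,
\end{equation}
and the following holds. Poisson processes of intensities $u\alpha_Q$ and $u\beta_Q$ can be coupled so that, with probability at least $1-e^{-T^{1/30}}$, the trace of the first contains that of the second if $T'=T_+$, and is contained in it if $T'=T_-$.
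\end{lemma}

\textit{Proof.} To a path $w$ with $T$ vertices we attach a random partner $\tilde w$, with density $k(w,\cdot)$ with respect to $\mathsf P$.

If $T'=T_+$, let $k(w,\tilde w)=p_{t+1}(w_{T-1},\tilde w_0)$. A walk and its partner are then the first and last $T$ vertices of a walk with $T'$ vertices. If $T'=T_-$, choose $i,j$ uniformly in $\{0,\dots,t-1\}$, set $\tilde w_j=w_{T-1-i}$, and complete $\tilde w$ by two independent walks. By reversibility,
\[
k(w,\tilde w)=t^{-2}\,|\{(i,j);\ 0\le i,j<t,\ w_{T-1-i}=\tilde w_j\}|.
\]
Following $w$ up to time $T-1-i$, and then $\tilde w$ from time $j$, we obtain after truncation a walk with $T'$ vertices contained in $w\cup\tilde w$.

Let $h_Q(\tilde w)=\frac1{T'}\sum_{w_0\in Q}\mathsf P(w)k(w,\tilde w)$. In both cases $\sum_Qh_Q=1/T'$. For $T'=T_\pm$ we define
\[
\frac{d\beta_Q}{d\mathsf P}(w)=\frac{1\{w_0\in Q\}}{T'}+\Big(h_Q(w)\mp\frac\eps T1\{w\subset Q^*\}\Big)_+,
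\]
so that \eqref{eq:sumbeta} holds. Let $(w^l)$ be a Poisson process of intensity $\frac u{T'}1\{w_0\in Q\}\mathsf P$. The soft local time construction of \cite{PT}, Section 4, realizes the partners $\tilde w^l$ as the points of a Poisson process $\Xi$ of intensity $\mathsf P\otimes ds$ lying under the graph of
\[
\Theta(\cdot)=\sum_l\xi_l\,k(w^l,\cdot).
\]
Here $\Xi$ is independent of $(w^l)$, and the $\xi_l$ are i.i.d.\ standard exponentials, independent of all the paths $w^l,\tilde w^l$. It suffices to compare $\Theta$ with $u(h_Q\mp\eps/T)$.

Let $k_*=t^{-6/5}$, and define $\Theta_*$ like $\Theta$, with $k\wedge k_*$ in place of $k$. For a fixed path, $\Theta_*$ has mean at most $uh_Q\le u/T$. Its centered log-Laplace transform is at most $2\lambda^2k_*u/T$ for $|\lambda|k_*\le1/2$. Hence
\begin{equation}\label{eq:bern}
P\big[|\Theta_*-E\Theta_*|>u\eps/2T\big]\le2\exp(-c\eps^2/Tk_*)\le2\exp(-cT^{0.06}).
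\end{equation}
If $T'=T_+$, then $k\le k_*$ and $\Theta$ depends only on the starting point. A union bound over $Q^*$ concludes.

Let $T'=T_-$. By Mecke's formula, the probability that $\Theta>u(h_Q+\eps/T)$ at some $\tilde w^l$ is at most
\[
u|Q|\,P\big[\Theta(\tilde w)+\xi k(w,\tilde w)>u(h_Q(\tilde w)+\eps/T)\big],
\]
where $(w,\tilde w,\xi)$ is an extra independent triple. Outside probability $CTe^{-ct^{1/4}}$, neither $w$ nor $\tilde w$ visits a vertex more than $t^{1/4}$ times. If $0\le f\le t^{1/4}$ and $\sum f=t$, then
\[
\sup_xE_x\sum_nf(X_n)\le\sum_n\min(t^{1/4},Ctn^{-3/2})\le Ct^{3/4}.
\]
By Khas'minskii's lemma, $\sum_nf(X_n)$ exceeds $t^{4/5}/2$ with probability at most $2e^{-ct^{1/20}}$. We apply this to the two halves of $\tilde w$ given $w$, and to each $w^l$ given $\tilde w$. Outside probability $T^Ce^{-ct^{1/20}}$, we get $k(w,\tilde w)\le k_*$ and $\Theta(\tilde w)=\Theta_*(\tilde w)$. Finally $P[\xi k_*>u\eps/2T]\le e^{-cT^{0.07}}$, and \eqref{eq:bern} concludes. $\square$

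\vspace{4mm}

Fix $c_1=1/200$. We apply the lemma to all cells with $Q^*\cap\Lambda\ne\emptyset$, and iterate along $T_{k+1}=(T_k)_+$ or $T_{k+1}=(T_k)_-$, with $T_0=T$. The errors and the changes of level are summable, and we obtain the following.

\begin{corollary}\label{cor:approx}
For $T\ge C$ and every increasing event $A$ depending on a finite set $\Lambda$,
\[
\PP^T_{u+T^{-c_1}}[A]-|\Lambda|e^{-T^{c_1}}\le\PP_u[A]\le\PP^T_{u-T^{-c_1}}[A]+|\Lambda|e^{-T^{c_1}}.
\]
\end{corollary}

We end the section with a renormalization scheme of the usual type \cite{Sz}. Given $a>0$ and a large $L_0$, let
\[
L_{k+1}=L_k^{1+a},\qquad K_k=\lceil L_k^{a/(4+4a)}\rceil.
\]
For a family of events $(\A_z)_{z\in V}$, put $\A^0_z=\A_z$. Let $\A^{k+1}_z$ be the event that $\A^k_y$ occurs for $K_k$ vertices $y\in B(z,L_{k+1})$ at mutual distances larger than $10L_k$. Given at most nine families,
\begin{equation}\label{eq:cascade}
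\parbox{0.84\textwidth}{if one of the events occurs at each vertex of a path from $z$ to $\partial B(z,L_k)$, then $\A^k_z$ occurs for one of the families.}
\end{equation}
This follows by induction. A path crossing the scale $L_{k+1}$ contains $cL_k^a\ge9K_k$ paths crossing the scale $L_k$, with starting points more than $10L_k$ apart.

\begin{lemma}\label{lem:renorm}
Let $(\A_z)$ be invariant under automorphisms, with $\A_z$ monotone and depending on $B(z,L_0)$. Write $q_k(v)=\PP_v[\bigcup_{z\in B_{L_k}}\A^k_z]$. If $L_0\ge C(a)$ and $q_0(v)\le L_0^{-2aD}$ for $|v-u|\le4L_0^{-c_1}$, then $q_k(u)\le e^{-L_k^c}$ for all $k\ge1$.
\end{lemma}

\textit{Proof.} The event $\A^k_z$ is monotone and depends on $B(z,2L_k)$. Cover $B_{2L_{k+1}}$ by $CL_k^{aD}$ balls of radius $L_k$. On the event defining $q_{k+1}$, translates of the event defining $q_k$ occur in $K_k$ of these balls, with centers more than $8L_k$ apart. These events are independent under $\PP^T$, with $T=\lceil L_k\rceil$. Two applications of Corollary~\ref{cor:approx} give
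\[
q_{k+1}(v)\le\Big(CL_k^{aD}\big(q_k(v\pm2L_k^{-c_1})+e^{-L_k^{c_1}/2}\big)\Big)^{K_k}+e^{-L_k^{c_1}/2},
\]
with the sign dictated by the monotonicity. If $q_k\le L_k^{-2aD}$, the right-hand side is at most $e^{-L_{k+1}^c}\le L_{k+1}^{-2aD}$. The changes of level sum to at most $4L_0^{-c_1}$. $\square$

\section{A covariance inequality and a priori bounds}\label{sec:cov}

Consider a Poisson process of paths of bounded length, with any locally finite intensity $\mu$. For an increasing local function $\Psi$ of its vacant set, define the influence of $\Lambda$ by
\[
I_\Lambda(\Psi)=\sum_{w\text{ meets }\Lambda}\mu(w)\,E[\Psi(\V)-\Psi(\V\setminus w)].
\]

\begin{lemma}\label{lem:cov}
Let $H$ be a local event, $F$ an event depending on a finite set $\Lambda$, and $b>0$. Assume one of the following:
\begin{itemize}
\item[(i)] $F$ is increasing, and $\Psi(\V')\ge\Psi(\V)+b$ whenever $\V\in H$, $\V'\in F$ and $\V'\supset\V$;
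\item[(ii)] $F$ is decreasing, and $\Psi(\V')\le\Psi(\V)-b$ whenever $\V\in H$, $\V'\in F$ and $\V'\subset\V$.
\end{itemize}
Then $b\,P[H]\,P[F]\le I_\Lambda(\Psi)$.
\end{lemma}

\textit{Proof.} By the Harris-FKG inequality and Strassen's theorem, there is an ordered coupling of $\V\sim P$ and $\V'\sim P[\,\cdot\,|F]$. Therefore
\[
|\mathrm{Cov}(1_F,\Psi)|=P[F]\,E|\Psi(\V')-\Psi(\V)|\ge b\,P[F]\,P[H].
\]
It remains to bound the covariance by $I_\Lambda(\Psi)$. Decomposing $\Psi$ into level sets, we can take $\Psi=1_A$. Condition on the paths avoiding $\Lambda$, which are independent of $F$, and let $\pi$ be the conditional probability of $A$. The conditional covariance is at most $\pi(1-\pi)$ in absolute value. The Poincar\'e inequality for the paths meeting $\Lambda$ gives $E[\pi(1-\pi)]\le I_\Lambda(1_A)$. $\square$

\vspace{4mm}

For $r\le R$, we say that a measure $P$ satisfies $\Gl(r,R)$ if
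\begin{equation}
P[x\lr y\text{ in }B_R]\ge1/R,\quad\text{for all }x,y\in B_r.
\end{equation}
This property survives when $r$ decreases or $R$ increases. By Corollary~\ref{cor:approx}, if $T$ is large and $\PP_u$ satisfies $\Gl(r,T)$, then $\PP^T_v$ satisfies $\Gl(r,2T)$ for $v\le u-T^{-c_1}$.

Let $\mathcal D(r,n,\ell)$ be the event that two vertices of $B_r$ lie in clusters of $\V\cap B_\ell$ with at least $n$ vertices, but are not connected in $B_{3\ell}$. Put $c_2=3D+3$.

\begin{lemma}\label{lem:two}
Let $T\ge r$ be large, and assume that $\PP^T_v$ satisfies $\Gl(r,2T)$ for all $v$ in an interval $J$. Let $\Psi$ be increasing and local. Suppose that on the local event $H_z$ there are $x,y\in B(z,r)$ such that every enlargement of $\V$ which connects them in $B(z,2T)$ raises $\Psi$ by at least $b$. Then
\begin{equation}\label{eq:russo}
b\sum_z\PP^T_v[H_z]\le-T^{c_2}\,\partial_v\EE^T_v[\Psi],\quad\text{for }v\in J.
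\end{equation}
In particular, for $\ell\ge2T$,
\begin{equation}\label{eq:twoarm}
\int_J\PP^T_v[\mathcal D(r,n,\ell)]\,dv\le CT^{c_2}/n.
\end{equation}
\end{lemma}

\textit{Proof.} Summing Lemma~\ref{lem:cov} over the pairs $x,y$ gives $b\,\PP^T_v[H_z]\le2T|B_r|^2I_{B(z,2T)}(\Psi)$. A path meets at most $T|B_{2T}|$ of these balls, and $I_V(\Psi)=-v\,\partial_v\EE^T_v[\Psi]$. This proves \eqref{eq:russo}.

Now take $\Psi=\sum_{\CC}(|\CC|-n)_+$, summed over the clusters of $\V\cap B_{2\ell}$. It is increasing, bounded by $|B_{2\ell}|$, and grows by $n$ when two clusters of size at least $n$ merge. We use \eqref{eq:russo} for the translates of $\mathcal D(r,n,\ell)$ to the vertices $z\in B_\ell$, integrate, and recall that $|B_{2\ell}|\le C|B_\ell|$. $\square$

\vspace{4mm}

Define
\begin{equation}
\hat u=\sup\{u\ge0;\ \theta_n(u)=n^{-o(1)}\text{ as }n\to\infty\}.
\end{equation}
Clearly $\hat u\ge u_*$. Equality is proved in Corollary~\ref{cor:tail}. Write $\theta_n^T(u)=\PP_u^T[o\lr\partial B_n]$ for $n\ge1$, and $\theta^T_0=1$.

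\begin{proposition}\label{prop:sub}
1) If $u>\hat u$, then $\theta_n(u)\le Ce^{-n^c}$.

2) Fix $T\ge2$. If $\theta^T_n(u)\ge1/n$ for all large $n$, then $\PP^T_v[o\lr\infty]>0$ for all $v<u$.
\end{proposition}

\textit{Proof.} We follow Duminil-Copin, Raoufi and Tassion \cite{DRT}. The collections of paths started at the different vertices are independent. Explore the clusters of $\partial B_k$ in $B_n$, with $k$ uniform in $\{1,\dots,n\}$. A given collection is revealed with probability at most $C|B_T|\Sigma_n/n$, where $\Sigma_n=\sum_{k<n}\theta^T_k$. The OSSS inequality \cite{OSSS}, the Poincar\'e inequality and the bound $1-\theta_n^T\ge1-e^{-u/T}$ give
\begin{equation}\label{eq:osss}
-\partial_u\theta^T_n\ge c\,T^{-D-1}\,\frac n{\Sigma_n}\,\theta^T_n.
\end{equation}
By Lemma 3.1 of \cite{DRT}, there is then a level above which $\theta_n^T$ decays exponentially, and below which it has a positive limit. This proves 2).

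For 1), fix $\hat u<v_1<v_2<v_3<v_4<u$. There is $\alpha\in(0,1)$ with $\theta_n(v_1)\le n^{-\alpha}$ for infinitely many $n$. For such an $n$, large enough, let $T=\lceil n^{\alpha/(2D+2)}\rceil$ and $L_0=n^2$. By Corollary~\ref{cor:approx}, $\theta_n^T\le2n^{-\alpha}$ at levels above $v_2$, so that $\Sigma_{L_0}/L_0\le3n^{-\alpha}$ there. Integrating \eqref{eq:osss} yields $\theta^T_{L_0}(v_3)\le\exp(-cn^{\alpha/2})$, and hence $\theta_{L_0}(v_4)\le e^{-L_0^c}$. We conclude with Lemma~\ref{lem:renorm} and \eqref{eq:cascade}, applied to $\A_z=\{z\lr\partial B(z,L_0)\}$. $\square$

\begin{proposition}\label{prop:glue}
If $u<\hat u$ and $\gamma>0$, then $\PP_u$ satisfies $\Gl(r,\exp(r^\gamma))$ for all large $r$.
\end{proposition}

\textit{Proof.} Fix $u_0\in(u,\hat u)$ and an integer $K$. Let $T$ be large and $\ell=T^{2c_2+2}$. We claim that for $v\le u_0$ and $r\le T$,
\begin{equation}\label{eq:step}
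\text{if $\PP_v$ satisfies $\Gl(r,T)$, then $\PP_{v-3T^{-c_1}}$ satisfies $\Gl(Kr,4\ell)$.}
\end{equation}
By \eqref{eq:twoarm}, there is $v'\in[v-2T^{-c_1},v-T^{-c_1}]$ with $\PP^T_{v'}[\mathcal D(r,\ell/2,\ell)]\le\ell^{-1/2}$. The Harris-FKG inequality and Corollary~\ref{cor:approx} give, for $x,y\in B_r$,
\[
\PP^T_{v'}[x\lr y\text{ in }B_{3\ell}]\ge\tfrac14\theta_\ell(u_0)^2-\ell^{-1/2}\ge\ell^{-1/(4K)}.
\]
The last step is where $u_0<\hat u$ is used. Two vertices of $B_{Kr}$ are joined by an $r$-path with $2K$ steps in $B_{Kr}$. So they are connected in $B_{4\ell}$ with $\PP^T_{v'}$-probability at least $\ell^{-1/2}$, and Corollary~\ref{cor:approx} proves \eqref{eq:step}.

The measure $\PP_{u_0}$ satisfies $\Gl(1,T_0)$ for all large $T_0$. Iterating \eqref{eq:step}, we find that $\PP_u$ satisfies $\Gl(K^j,T_j)$ for every $j$, with $\log T_j\le(2c_2+3)^j\log T_0$. It suffices to choose $K$ with $K^\gamma>2c_2+3$. $\square$

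\section{Scales at which disconnection is unlikely}\label{sec:disc}

Let $\eta=c_1/10$ and $R(r)=\exp(r^\eta)$. The goal of this section is the following.

\begin{theorem}\label{th:seed}
If $0<u<\hat u$, there are infinitely many integers $r$ such that
\begin{equation}\label{eq:seed}
\PP_u[B_r\nlr\partial B_{R(r)}]\le\exp(-r^{4\eta}).
\end{equation}
\end{theorem}

We first show that, should this fail, the interlacements could be compared at all scales with walks of one fixed length.

\begin{proposition}\label{prop:compare}
Let $u<v'<v<\hat u$, and assume that \eqref{eq:seed} fails for all large $r$. Then for every large $T$, every $n\ge C(T)$ and every $A=\{B_s\lr\partial B_n\}$ with $0\le s\le n/2$,
\[
\PP_v[A]\le\PP^T_{v'}[A]+e^{-\log^5n}\quad\text{and}\quad\PP^T_v[A]\le\PP_{v'}[A]+e^{-\log^5n}.
\]
\end{proposition}

\textit{Proof.} Use the notation of Lemma~\ref{lem:double}, and put $r=4T$, $R=R(r)$. We prove that if $T$ is large and $R<n/4$, then for levels $\lambda\in[v',v]$,
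\begin{equation}\label{eq:onestep}
\PP^{T_+}_\lambda[A]\le\PP^T_{\lambda-C\eps}[A]\quad\text{and}\quad\PP^T_\lambda[A]\le\PP^{T_-}_{\lambda-C\eps}[A].
\end{equation}
This suffices. Indeed, we iterate \eqref{eq:onestep} along $T_{k+1}=(T_k)_\pm$ up to the first $k$ with $R(4T_k)\ge n/4$. There $T_k^{c_1}\ge c\log^{10}n$, and we apply Corollary~\ref{cor:approx}.

Set $(\sigma_Q,\sigma'_Q)=(\lambda\alpha_Q,\lambda\beta_Q)$ if $T'=T_+$, and $(\sigma_Q,\sigma'_Q)=(\lambda\beta_Q,\lambda\alpha_Q)$ if $T'=T_-$. In both cases $\sigma'_Q$ has the smaller trace in the coupling of Lemma~\ref{lem:double}. We pass from $\sigma$ to $\sigma'$ one cell at a time, through intensities
\begin{equation}\label{eq:hybrid}
\mu=\phi\cdot\Big((1-\eps)\sum_{Q\in\mathcal J}\sigma'_Q+\sum_{Q\notin\mathcal J}\sigma_Q\Big),
\end{equation}
where $\mathcal J$ is the set of cells already treated and $\phi$ is a function on paths with values in $[1-\eps,1]$. Initially $\mathcal J=\emptyset$ and $\phi=1$.

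Any such $\mu$ lies between $(1-\eps)^2$ and $1$ times $\sum_{\mathcal J}\sigma'_Q+\sum_{\mathcal J^c}\sigma_Q$. Fix $u'\in(v,\hat u)$. By Lemma~\ref{lem:double} and Corollary~\ref{cor:approx}, a monotone event depending on a ball of radius $R$ has $P_\mu$-probability between its probabilities under $\PP_u$ and $\PP_{u'}$, up to an error $e^{-T^{c_1}/2}$. Proposition~\ref{prop:glue} and our assumption thus give, for all $z$ and $x,y\in B(z,r)$,
\begin{equation}\label{eq:openclose}
P_\mu[x\lr y\text{ in }B(z,R)]\ge\frac1{2R},\qquad P_\mu[B(z,r)\nlr\partial B(z,R)]\ge\frac12e^{-r^{4\eta}}.
\end{equation}

Let $Q\notin\mathcal J$ have center $z$, so that $Q^*\subset B(z,r)$. Let $\mathrm{Piv}$ be the event that $A$ holds for $\V\cup Q^*$ but not for $\V\setminus Q^*$. We claim that for every intensity \eqref{eq:hybrid},
\begin{equation}\label{eq:piv}
P_\mu[\mathrm{Piv}]\le\big(2R|B_r|^2+2e^{r^{4\eta}}\big)I_{B(z,R)}(1_A)\le e^{T^{c_1}}I_{B(z,R)}(1_A).
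\end{equation}
On $\mathrm{Piv}\cap A^c$, take a crossing in $\V\cup Q^*$, and let $x,y$ be its first and last vertices in $Q^*$. Every enlargement of $\V$ connecting $x$ to $y$ belongs to $A$, so Lemma~\ref{lem:cov}(i) applies to each pair $x,y$. On $\mathrm{Piv}\cap A$, all vacant crossings meet $Q^*$ and have diameter larger than $2R$. No subset of $\V$ in which $B(z,r)\nlr\partial B(z,R)$ can belong to $A$, so Lemma~\ref{lem:cov}(ii) applies. With \eqref{eq:openclose}, this proves \eqref{eq:piv}.

We treat $Q$ in two moves. Let $W$ be the set of paths meeting $B(z,R)$, let $\mu_\tau=(1-\tau1_W)\mu$ and $\delta=e^{-T^{c_1}}$. The first move replaces $\mu$ by $\mu_\delta$, updating $\phi$. A path is affected by at most $|B_{R+3T}|\le\eps/\delta$ such moves, so that $\phi$ stays above $1-\eps$. For $\tau\le\delta$, the Poisson law of intensity $\mu_\delta$ has density at most $e^{\delta\mu(W)}\le2$ with respect to that of intensity $\mu_\tau$. Russo's formula and \eqref{eq:piv} show that the probability of $A$ increases by at least
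\begin{equation}\label{eq:gain}
\tfrac12\,\delta\,e^{-T^{c_1}}P_{\mu_\delta}[\mathrm{Piv}].
\end{equation}

The second move replaces the component $\phi\sigma_Q\ge(1-\eps)\sigma_Q$ by $(1-\eps)\phi\sigma'_Q\le(1-\eps)\sigma'_Q$. We couple the two by Lemma~\ref{lem:double}, independently of the other components. The event $A$ can be lost only if the coupling fails and $\mathrm{Piv}$ occurs. Both components live in $Q^*$, so these two events are independent. The loss is at most $e^{-T^{1/30}}P_{\mu_\delta}[\mathrm{Piv}]$, which is smaller than \eqref{eq:gain}.

After all cells with $Q^*\cap B_n\ne\emptyset$ have been treated, we conclude that $A$ is at least as likely under $(1-\eps)^2\sum\sigma'_Q$ as under $\sum\sigma_Q$. By \eqref{eq:sumbeta}, this gives \eqref{eq:onestep}. $\square$

\vspace{4mm}

We now show that disconnection is unlikely for walks of fixed length. The proof adapts that of \cite{DERST}, with vacant balls in the role of sprinkled edges.

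\begin{proposition}\label{prop:finite}
Fix $T$ and $v<v_2$ with $\PP^T_{v_2}[o\lr\infty]>0$. Then $\PP^T_v[B_r\nlr\infty]\le e^{-cr}$ for all large $r$.
\end{proposition}

\textit{Proof.} Let $v_1\in(v,v_2)$ and $\rho=T+2$. Take independent Bernoulli fields $\xi,\zeta,\chi$ on $V$, of density $p$. Let $\W$ be the union of the vacant set at level $v_1$ and the balls of radius $\rho$ around the vertices where $\xi$ or $\zeta$ equals $1$. Let $\W^+$ be the union of $\W$ and the balls of radius $5\rho$ around the vertices where $\chi=1$.

For $p$ small, independently of $r$,
\begin{equation}\label{eq:erase}
P[B_r\lr\infty\text{ in }\W^+]\le\PP^T_v[B_r\lr\infty].
\end{equation}
To see this, let $f(\lambda,q)$ be the probability of $B_r\lr\partial B_n$ at level $\lambda$, when balls of radius $5\rho$ are added with density $q\le1/2$. Condition on the balls added at vertices other than $z$, and on the paths avoiding $B(z,5\rho)$. Let $\pi$ be the conditional probability of the connection without the ball at $z$. If this ball can be pivotal, then $\pi\ge e^{-\lambda|B_{5\rho}|}$, so it is pivotal with conditional probability $1-\pi\le C\pi(1-\pi)$. The Poincar\'e inequality gives $\partial_qf\le-C\partial_\lambda f$, and \eqref{eq:erase} follows. We fix such a $p$.

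Let $\CC$ be the component of $B_{r-1}$ in $\W^+\cup B_{r-1}$. It suffices to bound $P[|\CC|<\infty]$. For finite $K\supset B_{r-1}$, let $N(K)$ be the number of vertices of $B(K,5\rho)$ joined to infinity in $\W\setminus B(K,3\rho)$. We will prove that
\begin{equation}\label{eq:touch}
P[N(K)\ge r]\ge(1-p/2)^r.
\end{equation}
Assume this for the moment. The variable $N(K)$ is independent of $\{\CC=K\}$, because they involve disjoint sets of paths and Bernoulli variables. Let $\mathcal K$ be the union of the infinite components of $\W$, and define $\CC'$ like $\CC$, ignoring $\chi$ on $\mathcal K$. If $\CC$ is finite, then $\CC=\CC'$ and $\chi$ vanishes on $\mathcal K\cap B(\CC',5\rho)$. Conditioning on $\W$ and on $\chi$ off $\mathcal K$, we get
\[
(1-p/2)^r\,P[|\CC|<\infty]\le P[|\CC|<\infty,\ N(\CC)\ge r]\le(1-p)^r,
\]
which proves the proposition.

We turn to \eqref{eq:touch}. Let $b=1-e^{-(v_2-v_1)/T}$. Choose $\delta\le p/6$ such that, for nonnegative integer variables $Z$,
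\begin{equation}\label{eq:Z}
E[b^Z]\le\delta\quad\text{implies}\quad E[(1-p)^Z]\le p/6.
\end{equation}
By the zero-one law, there is $m$ with $\PP^T_{v_2}[B_m\lr\infty]\ge1-\delta^2$. Choose $j$ with $(1-p^{|B_{m+1}|})^j\le p/6$.

Put $U=B(K,4\rho)$ and $\CC_0=V\setminus B_n$, with $n$ much larger than the diameter of $U$. We grow sets $\CC_i$, disjoint from $U$, such that each vertex of $\CC_i\setminus\CC_0$ is joined to $\CC_0$ in $\W\setminus B(K,3\rho)$. After step $i$, we have revealed at most the paths meeting $B(\CC_i,1)$, the field $\zeta$ on $\CC_i$, and $\xi$ on $ij|B_{m+1}|$ vertices. We stop once $|\CC_i\cap B(U,\rho)|\ge r$. It suffices to show that each step raises this number with conditional probability at least $1-p/2$, and then to let $n\to\infty$.

Let $H=B(\CC_i,\rho-1)$ and $\Omega=V\setminus(U\cup H)$. No path meeting $\Omega$ has been revealed. Let $\partial_U$ and $\partial_H$ be the sets of vertices of $\Omega$ adjacent to $U$ and to $H$. For a ball $B$ of the graph induced on $\Omega$, let $\CC(B)$ be its component in $(\V\cup B)\cap\Omega$. Call $B$ \emph{central} if, at level $v_2$, $\CC(B)$ meets each of $\partial_U$ and $\partial_H$ with probability at least $1-\delta$.

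A ball of radius $m$ in $\Omega$ either meets $\partial_U\cup\partial_H$ or is a ball of $\G$. So $\CC(B)$ meets this union with probability at least $1-\delta^2$. By the Harris-FKG inequality, it meets one of the two sets with probability at least $1-\delta$. Along a path from $\partial_U$ to $\partial_H$ in $\Omega$, the first option holds at the beginning and the second at the end. Hence some vertex of the path is the center of a central ball of radius $m+1$.

At most $Cr$ neighbors of $U$ lie in $H$. By \eqref{eq:geom}, separating $U$ from infinity requires $cr^2$ vertices. Such a path can therefore avoid any given set of $Cr$ vertices. We can thus choose $j$ disjoint central balls on which $\xi$ has not been revealed. With probability at least $1-p/6$, we have $\xi\equiv1$ on one of them, say $B$.

Reveal $\CC(B)$ at level $v_1$, reveal $\zeta$ on it, and set $\CC_{i+1}=\CC_i\cup\CC(B)$. With probability at least $1-p/6$, the set $\CC(B)$ meets $\partial_U$, which gives a new vertex of $B(U,\rho)$. It is joined to $\CC_i$ outside $B(K,3\rho)$ as soon as $\xi$ or $\zeta$ equals $1$ somewhere on $\CC(B)\cap\partial_H$. This is automatic if $B$ meets $\partial_H$. Otherwise, let $Z=|\CC(B)\cap\partial_H|$. When the level is raised to $v_2$, a new path starts at each of these $Z$ vertices with probability $b^Z$. So $E[b^Z]\le\delta$, and by \eqref{eq:Z} the junction fails with probability at most $p/6$. This proves \eqref{eq:touch}. $\square$

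\vspace{4mm}

\textit{Proof of Theorem~\ref{th:seed}.} Suppose that \eqref{eq:seed} fails for all large $r$. Fix $u<v_1<v_2<v_3<v_4<\hat u$ and a large $T$. By Proposition~\ref{prop:compare},
\[
\theta_n^T(v_3)\ge\theta_n(v_4)-e^{-\log^5n}\ge1/n
\]
for large $n$. Propositions~\ref{prop:sub} and~\ref{prop:finite} give $\PP^T_{v_2}[B_r\nlr\infty]\le e^{-cr}$. Using Proposition~\ref{prop:compare} in the other direction,
\[
\PP_u[B_r\nlr\partial B_{R(r)}]\le\PP_{v_1}[B_r\nlr\partial B_{R(r)}]\le e^{-cr}+e^{-cr^{5\eta}},
\]
which is a contradiction. $\square$

\section{The supercritical phase}\label{sec:super}

We first turn \eqref{eq:seed} into the existence of a giant cluster at one scale. Given $R$, let $L=\lceil R^{3/2}\rceil$. Call $x$ \emph{heavy} if its cluster in $\V\cap B(x,2R\log^2R)$ has at least $R^2$ vertices. Given $\vartheta>0$, define the following events.
\begin{itemize}
\item[$E^+_z$:] some cluster of $\V\cap B(z,10L)$ has at least $\frac34\vartheta|B_L|$ heavy vertices in each of the balls $B(y,L)$, $y\in B(z,L)$.
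\item[$E^-_z$:] each of these balls contains at most $\frac54\vartheta|B_L|$ heavy vertices.
\end{itemize}
The first is increasing and the second decreasing. When both occur, we say that $z$ is \emph{good}. The cluster in $E_z^+$ is then unique, and we denote it by $\Gamma_z$. Counting heavy vertices shows that
\begin{equation}\label{eq:meet}
\Gamma_z\cap\Gamma_{z'}\ne\emptyset,\quad\text{if $z,z'$ are good and $d(z,z')\le L$.}
\end{equation}

\begin{proposition}\label{prop:giant}
Let $0<u_1<u_2<\hat u$. For arbitrarily large $R$, there are $\vartheta>0$ and $v\in[u_1,u_2]$ such that, at every level within $\log^{-2}R$ of $v$, all vertices of $B_{10L}$ are good with probability at least $1-R^{-1/3}$.
\end{proposition}

\textit{Proof.} Take $u_3\in(u_2,\hat u)$ and a large $r$ satisfying \eqref{eq:seed} at level $u_3$. Let $R=R(r)$ and $T=\lceil\exp(r^{\eta/2})\rceil=R^{o(1)}$. We work under $\PP^T_v$ with $v\le u_3-T^{-c_1}$. By Proposition~\ref{prop:glue}, these measures satisfy $\Gl(r+1,2T)$.

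We first show that heavy vertices are abundant. Put $n_j=2^{j-1}R$. Let $A_j(z)$ be the event that $B(z,r)$ meets a cluster of $\V\cap B(z,(j+1)R)$ with at least $n_j$ vertices, and let $f_j(v)=1-\PP^T_v[A_j(o)]$. By \eqref{eq:seed} and Corollary~\ref{cor:approx}, $f_0\le2e^{-\log^4R}$.

Suppose that $n_j\le R^2$, that $A_j(z)$ holds for all $z\in B_R$, and that $A_{j+1}(o)$ fails. Then $B_r$ meets a cluster $\CC$ of $\V\cap B_{(j+2)R}$ with $n_j\le|\CC|<2n_j$. Let $Z=B(\CC,r)$ and $z_i=|Z\cap B_i|$, and let $k$ be the number of vertices of $B_R\setminus Z$ adjacent to $Z$. For $R/2\le i\le R-1$ we have $z_i\ge R/4$, and by \eqref{eq:geom},
\[
z_{i+1}-z_i+k\ge cz_i^{2/3}.
\]
If $k\le R^{1/2}$, this forces $|Z|\ge cR^3$, whereas $|Z|\le2R^2|B_r|$. Hence $k>R^{1/2}$. For each of these $k$ vertices $z$, the ball $B(z,r+1)$ meets $\CC$ and another cluster of size at least $n_j$. Joining the two produces $A_{j+1}(o)$. So \eqref{eq:russo} gives
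\[
f'_{j+1}(v)\ge R^{1/2}T^{-c_2}\big(f_{j+1}(v)-|B_R|f_j(v)\big),
\]
and therefore $f_{j+1}(v-R^{-1/4})\le|B_R|f_j(v)+e^{-R^{1/5}}$. After $C\log R$ steps we conclude that
\begin{equation}\label{eq:heavy}
\PP^T_v[B_r\text{ contains no heavy vertex}]\le e^{-\log^3R},\quad\text{for }v\le u_2.
\end{equation}

Let $\vartheta(v)=\PP^T_v[o\text{ is heavy}]$. On $[u_1,u_2]$ this function is monotone and at least $1/(2|B_r|)\ge\log^{-C}R$. So it varies by a factor at most $1.01$ on some subinterval $[v-2s,v+2s]$, with $s\asymp1/\log R$. Put $\vartheta=\vartheta(v)$.

The heaviness indicators have range of dependence at most $5R\log^2R$. Splitting them into independent classes and using Hoeffding's inequality, we see that at every level of this subinterval, outside probability $e^{-R}$,
\begin{equation}\label{eq:density}
\text{each $B(y,L)$, $y\in B_{2L}$, has between $0.9\vartheta|B_L|$ and $1.1\vartheta|B_L|$ heavy vertices.}
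\end{equation}
This takes care of $E^-_z$ for $z\in B_L$.

By \eqref{eq:twoarm}, the event $\mathcal D(r+1,R^2,3R\log^2R)$ has probability at most $R^{-2+o(1)}$ at some level in $[v+s,v+2s]$. Join $x,y\in B_{3L}$ by a path of length at most $6L$ in $B_{3L}$, and apply this bound and \eqref{eq:heavy} at each of its vertices. The probability that $x$ and $y$ are heavy but not connected in $B_{4L}$ is then at most $R^{-1/2+o(1)}$. By Markov's inequality, outside probability $R^{-1/2+o(1)}$ there are fewer than $0.1(\vartheta|B_L|)^2$ such ordered pairs. If \eqref{eq:density} also holds, some heavy vertex is connected in $B_{4L}$ to all but $0.15\vartheta|B_L|$ of the heavy vertices of $B_{3L}$. This implies $E^+_z$ for all $z\in B_L$.

We finish by covering $B_{10L}$ with $C$ balls of radius $L$, and using monotonicity and Corollary~\ref{cor:approx}. $\square$

\vspace{4mm}

Let $\mathcal U_N$ be the event described in \eqref{eq:main}.

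\begin{theorem}\label{th:main}
For every $0<u<\hat u$, and in particular for $0<u<u_*$, there are $c,C$ such that $\PP_u[\mathcal U_N]\ge1-Ce^{-N^c}$ for all $N$.
\end{theorem}

\textit{Proof.} We work with the labeled process of trajectories, under its law $\PP$. Take $R$ large, $\vartheta$ and $v>u$ as in Proposition~\ref{prop:giant}. Goodness will refer to $\V^v$, so that $\Gamma_z\subset\V^v\subset\V^u$. We use the scales of Section~\ref{sec:model}, with $L_0=10L$ and $a=1/(10D)$. Write $U_z=B(z,L)$ and $U'_z=B(z,5L)$.

\vspace{2mm}
\textit{Step 1: emptying a ball.} Split the trajectories of $\I^u$ into two classes, with labels in $[0,u/2]$ and in $(u/2,u]$, and with traces $\I_1$ and $\I_2$. Let $\delta=\exp(-L^{1/4})$. A \emph{belt} of class $i$ at $z$ is a connected subset of $\I_i\cap U'_z\setminus U_z$ which a walk from any point of $U_z$ hits before leaving $U_z'$ with probability at least $1-\delta$. When there are belts, we select one by a rule depending only on $\I_i$. An \emph{escape} at $z$ is a piece of a trajectory, read forwards or backwards, which runs from $U_z$ to its next exit from $U'_z$ and avoids the selected belt of the other class.

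Call $z$ \emph{regular} if it is good, both classes have a belt at $z$, there is no escape at $z$, and the trajectories of $\I^u$ make at most $M=L_0^{3D}$ visits to $U_z'$.

Let $z$ be regular and consider an excursion inside $U'_z$ of a trajectory of $\I^u$. Its two endpoints lie in the same component of $\I^u\cap U'_z\setminus U_z$. This is clear if it avoids $U_z$. Otherwise, its parts before the first and after the last visit to $U_z$ both meet the belt of the other class. We replace each excursion by a path with the same endpoints, of length at most $3|U'_z|$, whose range is this component. This defines a map $\varphi_z$ on the configurations in which $z$ is regular. Every component that disappears is adjacent to $U_z$. Hence
\begin{equation}\label{eq:phi}
\parbox{0.84\textwidth}{$\varphi_z$ adds to $\V^u$ a connected subset of $U_z'$ containing $U_z$, and changes neither $\V^u$ nor $\V^v$ outside $U_z'$.}
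\end{equation}
Given the endpoints of the excursions and the rest of the configuration, the excursions are independent by the Markov property. Each equals a given admissible path of length $l$ with probability at least $\Delta^{-l}/g(o,o)$. There are at most $M$ excursions when $z$ is regular. So, for every event $F$,
\begin{equation}\label{eq:cost}
\PP[z\text{ is regular},\ \varphi_z(\omega)\in F]\le C(L)\,\PP[F].
\end{equation}

\vspace{2mm}
\textit{Step 2: irregular vertices form small components.} We claim that, if $R$ was chosen large,
\begin{equation}\label{eq:irreg}
\PP[\text{a path of irregular vertices joins $z$ to }\partial B(z,n)]\le Ce^{-n^c}.
\end{equation}
Irregularity is covered by nine families: the failure of $E^+$ or of $E^-$, the absence of a belt in either class, an escape of either class in either direction, and too many visits. By \eqref{eq:cascade}, it suffices to prove $\PP[\A^k_z]\le e^{-L_k^c}$, $k\ge1$, for each of them. For $E^\pm$ this follows from Proposition~\ref{prop:giant} and Lemma~\ref{lem:renorm}.

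The absence of a belt is monotone in $\I_i$. To apply Lemma~\ref{lem:renorm}, we check that $\I=\I^{u/4}$ contains a belt with probability at least $1-e^{-L^c}$. Let $\Pi=\Pi(B(z,2L))$. A vertex outside $B(z,4L)$ lies on a bi-infinite geodesic, one half of which avoids $B(z,2L)$. So a walk from $U_z$ must hit $\Pi$ before leaving $U'_z$. Let $\rho=cL$ with $c$ small. By \eqref{eq:DPR}, we may assume that for each $y\in\Pi$, the vertices of $\I\cap B(y,2\rho)$ are joined in $\I\cap B(y,L/2)$. By \eqref{eq:law} and the bound on capacities, a walk from $y$ leaves $B(y,\rho)$ without hitting $\I$ with averaged probability at most $\exp(-c\rho^{1/3})$. By Markov's inequality, we may also assume that, given $\I$, this probability is at most $\delta$ for all $y\in\Pi$. By \eqref{eq:cut}, the sets $\I\cap B(y,\rho)$, $y\in\Pi$, then lie in one component of $\I\cap U_z'\setminus U_z$, which is a belt.

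For the last five families we use a union bound. On $\A^k_z$ there is a tree of depth $k$ whose $m_k=K_0\cdots K_{k-1}$ leaves $y$ all satisfy $\A_y$. The number of possible trees is at most
\[
\prod_{j<k}|B_{L_{j+1}}|^{m_k/m_j}\le L_0^{Cm_k}.
\]
Fix one, and let $S$ be the union of the disjoint balls $U'_y$ around its leaves. A ball of radius $2L_j$ contains at most $m_j$ leaves, and $m_{j+1}\le L_j^{1/2}$. Since $g(x,y)\le C/d(x,y)$,
\[
\bar g:=\sup_x\sum_{y\in S}g(x,y)\le C|B_{L_0}|\Big(1+\sum_jm_{j+1}/L_j\Big)\le CL_0^D.
\]

Condition on one class. Let $n(w)$ be the number of leaves at which a trajectory $w$ of the other class escapes forwards. Escapes at different leaves are disjoint in time. So \eqref{eq:palm} and the Markov property give $\int\binom{n(w)}l\,d\nu\le|S|\,\bar g^{\,l-1}\delta^l$ for $l\ge1$. With $\lambda=\delta^{-1/2}$, the probability of a forward escape at every leaf is at most
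\[
\lambda^{-m_k}\exp\Big(u\int\big((1+\lambda)^{n(w)}-1\big)d\nu\Big)\le\lambda^{-m_k}e^{2u\lambda\delta|S|}\le(2\sqrt\delta)^{m_k}.
\]
Backward escapes are treated by time reversal. If $n(w)$ is instead the number of visits to $S$, the same moment bound holds with $\delta$ replaced by $1$. Taking $\lambda=1/(2\bar g)$, the probability of $Mm_k$ visits is at most $(1+\lambda)^{-Mm_k}e^{u|S|}\le e^{-L_0m_k}$. In all five cases $\PP[\A^k_z]\le e^{-m_k}\le e^{-L_k^c}$. This proves \eqref{eq:irreg}.

\vspace{2mm}
\textit{Step 3: the backbone.} From now on $R$ is fixed and $N$ is large. Let $\gamma=1/(10D^3)$ and $\ell=\lceil N^{2D\gamma}\rceil$. Let $\mathcal H$ be the event that every component $K$ of irregular vertices meeting $B_{3N}$ has diameter at most $N^\gamma$. By \eqref{eq:irreg}, $\PP[\mathcal H^c]\le Ce^{-N^c}$. On $\mathcal H$, isoperimetry gives $|\widehat K|\le C|K|^{3/2}\le\ell$ for these components.

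Call a vertex of $B_{3N}$ \emph{free} if it lies in none of these sets $\widehat K$. Free vertices are regular. If $\widehat K$ is maximal for inclusion and meets $B_{2N}$, then all of $\Pi(K)$ is free. Indeed, a vertex of $\Pi(K)$ is regular, and a finite component of $V\setminus K'$ containing it would also contain $K$. Using \eqref{eq:cut} to go around the maximal sets, we see that on $\mathcal H$:
\begin{itemize}
\item[(a)] every connected subset of $B_{2N}$ with more than $\ell$ vertices contains a free vertex;
\item[(b)] two free vertices joined by a path in $B_{2N}$ are joined by a $\kappa$-path of free vertices within distance $\ell$ of that path.
\end{itemize}
By \eqref{eq:meet}, the clusters $\Gamma_z$ of the free vertices $z\in B_{3N/2}$ lie in a single cluster of $\V^u\cap B_{2N}$. We call it the backbone. By (a), it joins $B_{N/10}$ to $\partial B_N$.

Call $z$ \emph{anchored} if a $\kappa$-path of good vertices leads from $z$ out of $B(z,\ell)$. Let $Y$ be the union of the $\Gamma_z$ with $z$ anchored. The events $\{z\text{ is anchored}\}$ and $\{z\in Y\}$ depend only on $\V^v\cap B(z,2\ell)$. Filling in the $\kappa$-path and using (a) and \eqref{eq:meet}, we see that on $\mathcal H$ the backbone contains $Y\cap B_{1.1N}$.

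\vspace{2mm}
\textit{Step 4: long clusters meet $Y$.} Fix $x\in B_N$ and $J=\lfloor N/200\ell\rfloor$. For $1\le j\le J$, let $A_j$ be the event that the cluster of $x$ in $\V^u\cap B(x,20j\ell)$ meets $\partial B(x,20j\ell)$ but not $Y$. These events decrease with $j$. By Step 3, it remains to prove that $\PP[A_J]\le Ce^{-N^c}$.

Let $\omega\in A_{j+1}\cap\mathcal H$. By (a), the cluster in $A_{j+1}$ contains a free vertex $z$ with $8\ell\le d(x,z)-20j\ell\le10\ell$. Let $\omega'=\varphi_z(\omega)$. There is a free vertex $z'$ with $3\ell\le d(z,z')\le5\ell$. By (b), $z'$ is anchored, and $\Gamma_{z'}$ is joined to $\Gamma_z$ in $B(z,8\ell)$. The modification is far from $z'$, so $\Gamma_{z'}\subset Y(\omega')$. Since $\Gamma_z$ meets $U_z$, we deduce from \eqref{eq:phi} that in $\omega'$,
\begin{equation}\label{eq:joined}
\text{$z$ and all newly vacant vertices are joined to $Y$ inside $B(z,8\ell)$.}
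\end{equation}
The event $A_j$ is not affected. Hence $\omega'\in A_j\setminus A_{j+1}$.

We can almost recover $z$ from $\omega'$. Let $y(\omega')$ be the endpoint of a shortest path from $x$ to $Y$ in $\V^u\cap B(x,20(j+1)\ell)$, chosen by a fixed rule. If this path has no newly vacant vertex, then $y(\omega')\in Y(\omega')\setminus Y(\omega)$, so it lies within $3\ell$ of $z$. Otherwise, by \eqref{eq:joined}, the path ends at most $|B_{8\ell}|$ steps after such a vertex. In both cases $d(z,y(\omega'))\le2|B_{8\ell}|$. We sum \eqref{eq:cost} over $z$ and obtain
\[
\PP[A_{j+1}\cap\mathcal H]\le C\ell^{D^2}\,\PP[A_j\setminus A_{j+1}]\le N^{1/4}\big(\PP[A_j]-\PP[A_{j+1}]\big).
\]
It follows that $\PP[A_J]\le\PP[\mathcal H^c]+(1+N^{-1/4})^{1-J}$. Since $J\ge N^{1/2}$, the proof is complete. $\square$

\begin{corollary}\label{cor:tail}
We have $\hat u=u_*$, and \eqref{eq:tail} holds.
\end{corollary}

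\textit{Proof.} Let $0<u<\hat u$. Suppose that $\mathcal U_n$ holds for all $n\ge N$, with $N$ large. The crossings given by consecutive events are connected to each other, so they belong to an infinite cluster. If $o\lr\partial B_N$, then $o$ belongs to this cluster. Theorem~\ref{th:main} thus gives $\theta(u)>0$ and \eqref{eq:tail}. Levels above $\hat u$ are covered by Proposition~\ref{prop:sub}. $\square$

\section{Locality of the critical value}\label{sec:local}

The constant in \eqref{eq:cut} need not stay bounded along a convergent sequence of graphs. We will use random geodesics in its place.

\begin{theorem}\label{th:local}
Let $\G$ be a transient transitive graph of polynomial growth, and let $\G_j$ be connected transient transitive graphs with $\G_j\to\G$. Then $u_*(\G_j)\to u_*(\G)$.
\end{theorem}

\textit{Proof.} We use two consequences of the structure theory of Tessera and Tointon \cite{TT}. If a transitive graph satisfies $|B_{3n}|\le K|B_n|$ for one $n\ge n_0(K)$, then $|B_{3m}|\le C(K)|B_m|$ for all $m\ge n$. Also, there is a universal $c$ such that a transitive graph with $|B_n|<cn^3$ for some $n$ has at most quadratic growth, and is therefore recurrent.

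Consequently, for large $j$ the graphs $\G_j$ are uniformly doubling and satisfy $|B_n|\ge cn^3$. They have polynomial growth, so they are unimodular. Cubic growth implies the isoperimetric and heat kernel bounds of \eqref{eq:geom}, see \cite{LyP,Wo}. Thus \eqref{eq:geom} holds uniformly in $j$, with an exponent $D'$ in place of $D$.

Corollary~\ref{cor:approx} and Lemma~\ref{lem:renorm} used only \eqref{eq:geom}, so they hold uniformly as well. For fixed $T$, the measures $\PP^T$ on $\G$ and $\G_j$ agree on any given ball when $j$ is large. Take a family of monotone events with $q_0\le e^{-L_0^c}$ on $\G$, throughout a fixed neighborhood of a level $v$, and with $L_0$ large. Applying Corollary~\ref{cor:approx} to both graphs with $T=L_0$, we find that
\begin{equation}\label{eq:transfer}
\text{the conclusion of Lemma~\ref{lem:renorm} holds on $\G_j$ at level $v$, for all large $j$.}
\end{equation}

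Let $v>u_*(\G)$. By \eqref{eq:tail}, this applies to $\A_z=\{z\lr\partial B(z,L_0)\}$. By \eqref{eq:cascade}, there is no infinite cluster on $\G_j$ at level $v$. Hence $\limsup u_*(\G_j)\le u_*(\G)$.

Now let $0<v<u_*(\G)$ be a continuity point of $\theta$. Choose $s>0$ and $r$ with $v+2s<u_*(\G)$, $\theta(v+2s)\ge0.95\,\theta(v)$ and $\theta_r(v-2s)\le1.05\,\theta(v)$. Take a large $N$ with $|B_{N+1}|\le1.05|B_N|$, and consider the following monotone events.
\begin{itemize}
\item[$F^+_z$:] some cluster of $\V\cap B(z,2N)$ has at least $\frac34\theta(v)|B_N|$ vertices in $B(z,N)$.
\item[$F^-_z$:] at most $\frac54\theta(v)|B_N|$ vertices $x\in B(z,N+1)$ satisfy $x\lr\partial B(x,r)$.
\end{itemize}
On $\G$, at levels within $s$ of $v$, they fail with probability at most $e^{-N^c}$. For $F^-$, this follows from Corollary~\ref{cor:approx} with $T=\lceil\sqrt N\rceil$ and Hoeffding's inequality. The same argument shows that at least $\frac34\theta(v)|B_N|$ vertices $x\in B(z,N)$ satisfy $x\lr\partial B(x,\sqrt N)$. By \eqref{eq:tail} and \eqref{eq:main} at level $v+s$, they lie in one cluster of $\V\cap B(z,2N)$, which gives $F^+$.

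We apply \eqref{eq:transfer} to the complements of $F^+$ and $F^-$, with $L_0=2N$ and $a=2D'$, and work on $\G_j$. Call $z$ \emph{$k$-good} if $\A^k_z$ occurs for neither family. The clusters given by $F^+$ at adjacent $0$-good vertices intersect. So it suffices to find an infinite component of $0$-good vertices.

If $z$ is $(k+1)$-good, then at most $2K_k|B_{10L_k}|\le L_{k+1}$ vertices of $B(z,L_{k+1})$ fail to be $k$-good. Let $\rho=\lfloor L_{k+1}/2\rfloor$, and join each pair of vertices at distance at most $2\rho$ by a uniformly chosen geodesic. By the mass transport principle, a given vertex lies on at most $(2\rho+1)|B_{2\rho}|$ of these geodesics on average. The proportion of pairs in $B(z,\rho)$ not joined by a $k$-good path is therefore at most
\[
L_{k+1}(2\rho+1)|B_{2\rho}|/|B_\rho|^2\le C/L_{k+1}.
\]
So one component of $k$-good vertices contains all but this proportion of $B(z,\rho)$. By doubling, this component is the same for adjacent $(k+1)$-good vertices. We have thus associated to each $(k+1)$-good component $\CC$ a $k$-good component $\pi(\CC)$, with $\CC\subset B(\pi(\CC),L_{k+1})$.

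By the Borel-Cantelli lemma, almost surely $B(o,L_{k+1})$ lies in a $k$-good component $\CC_k$ for all large $k$. Then $\pi(\CC_{k+1})=\CC_k$, so the $0$-good component $\pi^k(\CC_k)$ is eventually independent of $k$. It comes within distance $2L_k$ of every vertex of $B(o,L_{k+1})$, and hence it is infinite. So $u_*(\G_j)\ge v$ for large $j$. Continuity points of $\theta$ are dense, and the theorem follows. $\square$

\end{document}
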